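\documentclass[11pt]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ques}[thm]{Question}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\dist}{dist}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\gen}[1]{\langle #1\rangle}

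\begin{document}

\title{Linearity and profinite completions of hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct torsion-free residually finite hyperbolic groups $G_1<G_2$ such that the inclusion induces an isomorphism $\widehat{G_1}\cong\widehat{G_2}$, the group $G_1$ embeds in some $\GL(d,\RR)$, and $G_2$ is not linear over any field.
So finite quotients do not detect linearity even among hyperbolic groups, and Grothendieck's problem on profinite completions has a negative answer within this class.
We also construct an infinite ascending chain of pairwise non-isomorphic torsion-free linear hyperbolic groups in which every inclusion induces an isomorphism of profinite completions.
Both constructions are driven by the Galois action on the \'etale fundamental group of a compact ball quotient.
\end{abstract}

\maketitle

\noindent \textbf{AMS Classification numbers (2020)} Primary: 20F67, 20E18; Secondary: 20E26, 20H20, 14H30

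\section{Introduction}\label{sec:intro}

By a \emph{linear} group we mean a subgroup of $\GL(d,k)$ for some integer $d$ and some field $k$.
Finitely generated linear groups are residually finite, and one may ask whether their finite quotients remember that they are linear.
A property is \emph{profinite} if, among finitely generated residually finite groups, it depends only on the profinite completion.

A natural test is provided by \emph{Grothendieck pairs}.
These are inclusions $G_1<G_2$ of finitely generated residually finite groups that induce an isomorphism $\widehat{G_1}\to\widehat{G_2}$.
Grothendieck \cite{Gro} proved that every finite-dimensional representation of $G_1$ then extends uniquely to $G_2$, and he asked whether $G_1=G_2$ when both groups are finitely presented.
Platonov and Tavgen' \cite{PT} found proper pairs of finitely generated groups, and Bridson and Grunewald \cite{BG} found finitely presented ones.
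Recently Jang \cite{Jang} constructed a pair in which $G_1$ is linear and $G_2$ is not.
This settled a question of Jaikin-Zapirain and Lubotzky \cite{JL} and of Bridson \cite{Bri}: linearity is not a profinite property.

These three constructions use fiber products, so the groups contain infinite subgroups that commute with each other.
In Jang's example the obstruction to linearity is a solvable subgroup whose center is an infinite elementary abelian group.
Neither feature is available in negative curvature, where several rigidity theorems hold.
For instance, lattices in $\mathrm{PSL}(2,\CC)$ are distinguished from one another by their finite quotients \cite{Liu,Xu}.
In the other direction, Baumslag \cite{Bau} and Stover \cite{Sto} gave non-isomorphic hyperbolic groups with the same completion, but their examples are linear and come in finite families.
The Rips construction gives Grothendieck pairs with $G_2$ hyperbolic, but there $G_1$ is not finitely presented \cite[Section 4]{JL}.
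Residually finite hyperbolic groups that are not linear were first found by Tholozan and Tsouvalas \cite{TT}.
This leaves the following questions.

\begin{ques}\label{ques:main}
Consider only residually finite hyperbolic groups.
\begin{enumerate}[label=(\alph*)]
\item Is linearity determined by the profinite completion?
\item Is every Grothendieck pair an equality?
\item Does the profinite completion determine the group up to finitely many possibilities?
\end{enumerate}
\end{ques}

To our knowledge all three were open. Our first theorem answers (a) and (b).

\begin{thm}[Theorem \ref{thm:main1}]\label{thm:intro1}
There are torsion-free residually finite hyperbolic groups $G_1<G_2$ such that:
\begin{enumerate}[label=(\arabic*)]
\item the inclusion induces an isomorphism $\widehat{G_1}\cong\widehat{G_2}$;
\item $G_1$ embeds in $\GL(d,\RR)$ for some $d$;
\item $G_2$ is not linear over any field.
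\end{enumerate}
\end{thm}

Our second theorem answers (c), and shows that (b) fails even for linear groups.

\begin{thm}[Theorem \ref{thm:main2}]\label{thm:intro2}
There are torsion-free hyperbolic groups $H_0<H_1<H_2<\cdots$ such that:
\begin{enumerate}[label=(\arabic*)]
\item every inclusion $H_n<H_{n+1}$ induces an isomorphism of profinite completions;
\item the union of the $H_n$ embeds in $\GL(d,\RR)$ for some $d$;
\item the Euler characteristics $\chi(H_n)$ are strictly increasing, so the $H_n$ are pairwise non-isomorphic.
\end{enumerate}
\end{thm}

The idea behind both theorems is as follows.
Small cancellation theory easily produces a hyperbolic group $L$ with a proper, finitely generated, virtually free subgroup $C$ that is dense in the profinite topology.
Then $L\to L*_CL$ induces an isomorphism of completions.
However, the double is not residually finite, because its two halves coincide in every finite quotient.
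We repair this by inserting a third group between the halves.
We build a hyperbolic group $N$ with two copies $C$ and $C'$ of the same group, which form an almost malnormal quasiconvex family but are \emph{conjugate in $\widehat N$}.
For groups $L$ and $J$ containing $C$, we put
\[
\cG(L,J)=L*_{C}N*_{C'}J .
\]
In finite quotients this group behaves as if $L$ and $J$ were glued directly along $C$.
Geometrically they are kept apart: $\cG(L,J)$ is hyperbolic whenever $L$ and $J$ are, however distorted $C$ is in them.
Moreover, $\cG(L,J)$ is linear (or residually finite) as soon as $L$ and $J$ lie in a common linear (or residually finite) group, in which they may overlap arbitrarily.
The two theorems follow from suitable choices of $L$ and $J$.

The element of $\widehat N$ that conjugates $C$ to $C'$ comes from arithmetic.
A triangle of totally geodesic curves in a compact ball quotient gives an equation $d_1d_0d_2=1$ whose unknowns range over the three curve groups.
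Negative curvature allows only finitely many discrete solutions, while the Galois action produces infinitely many profinite ones.
This is modelled on the pentagon relation of Drinfeld and Ihara \cite{Dri,Iha}.
Galois conjugation was used to compare profinite completions by Serre \cite{Ser} and, for ball quotients, by Stover \cite{Sto}.
Hyperbolic groups that are not residually finite were constructed very recently \cite{OAI,LM}.
We do not use those examples; see Remark~\ref{rmk:nonrf} for the connection.

Section~\ref{sec:prelim} collects the tools we need.
Section~\ref{sec:galois} contains the Galois argument, and Section~\ref{sec:machine} constructs the groups $\cG(L,J)$.
Theorems~\ref{thm:intro1} and~\ref{thm:intro2} are proved in Sections~\ref{sec:main1} and~\ref{sec:main2}, which are independent of each other.

\section{Preliminaries}\label{sec:prelim}

\subsection{Profinite completion and separability}

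The words \emph{dense} and \emph{closure} refer to the profinite topology, and closed subsets are called \emph{separable}.
For $P<\Gamma$, we write $\overline P$ for the closure of the image of $P$ in $\widehat\Gamma$.
An element of $\Gamma$ lies in the closure of a product of subgroups $P_1\cdots P_n$ exactly when its image lies in $\overline{P_1}\cdots\overline{P_n}$.
Two homomorphisms from $\Gamma$ to a profinite group are equal if they agree on a dense subgroup.
A homomorphism $\Gamma_1\to\Gamma_2$ induces an isomorphism of completions if and only if $\Hom(\Gamma_2,\Phi)\to\Hom(\Gamma_1,\Phi)$ is bijective for every finite group $\Phi$.
In that case the same holds for any finite index subgroup of $\Gamma_2$ and its preimage.

For $P<\Gamma$, let $\sigma$ be a new involution and put
\[
\Gamma_P=\Gamma*_P\bigl(P\times\gen{\sigma}\bigr).
\]
For a coset $v=\gamma P$, write $\sigma_v=\gamma\sigma\gamma^{-1}$.
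The kernel of the retraction $\Gamma_P\to\Gamma$ is the free product of the groups $\gen{\sigma_v}$.
So every element has a unique normal form $\sigma_{v_1}\cdots\sigma_{v_n}\gamma$ with $\gamma\in\Gamma$ and $v_i\ne v_{i+1}$.

\begin{lem}\label{lem:rf}
If $\Gamma$ is residually finite and $P$ is separable, then $\Gamma_P$ is residually finite.
\end{lem}
\begin{proof}
Given a nontrivial normal form, choose a finite quotient $\Phi$ of $\Gamma$ in which distinct cosets $v_i$ remain distinct, and in which $\gamma$ survives if $\gamma\neq1$.
The element then survives in the virtually free group $\Phi_{P'}$, where $P'$ is the image of $P$.
\end{proof}

\subsection{Hyperbolic groups and small cancellation}

A family of subgroups $P_i<\Gamma$ is \emph{malnormal} (respectively \emph{almost malnormal}) if $P_i\cap\gamma P_j\gamma^{-1}$ is trivial (respectively finite) unless $i=j$ and $\gamma\in P_i$.

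\begin{prop}\label{prop:comb}
Let $P_1,\dots,P_n$ be an almost malnormal family of infinite quasiconvex subgroups of a hyperbolic group $\Gamma$.
Let $A_i$ be any hyperbolic group containing $P_i$.
Then the group obtained by amalgamating each $A_i$ to $\Gamma$ along $P_i$ is hyperbolic.
\end{prop}
\begin{proof}
The group $\Gamma$ is hyperbolic relative to the $P_i$ by \cite[Theorem 7.11]{Bow}.
Hence the amalgam is hyperbolic relative to the $A_i$ by \cite[Theorem 0.1(2)]{Dah}.
It is therefore hyperbolic by \cite[Corollary 2.41]{Osi}.
\end{proof}

Note that $P_i$ need not be quasiconvex in $A_i$.

Let $\cS$ be the class of hyperbolic groups that act properly and cocompactly on a CAT(0) cube complex.
It contains the cyclic groups and the finitely presented $C'(1/6)$ groups \cite{Wis}.
It is closed under free products and under direct products with finite groups.

\begin{prop}\label{prop:S}
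\begin{enumerate}[label=(\arabic*)]
\item A group in $\cS$ is linear over $\ZZ$, and its quasiconvex subgroups are separable \cite{Agol,HW}.
\item Consider a quotient of a free product of finitely many groups in $\cS$ by finitely many relators that satisfy $C'(1/6)$ over the free product.
The factors embed in the quotient, and the quotient is hyperbolic relative to them \cite{Pan} and belongs to $\cS$ \cite[Theorem 1]{MS}.
In particular, the factors are quasiconvex.
\end{enumerate}
\end{prop}

All our small cancellation relators are built from the words
\[
w_j(p,q)=pq^{100j+1}\,pq^{100j+2}\cdots pq^{100j+100}\qquad(j\ge1).
\]

\begin{lem}\label{lem:words}
Let $p\ne1$ and $q$ lie in different factors of a free product, and let the order of $q$ be infinite or greater than $200(k+1)$.
Then $w_1(p,q),\dots,w_k(p,q)$ freely generate a free group that meets every factor trivially.
If each of $g_1,\dots,g_k$ has at most three syllables, then the relators $g_j^{-1}w_j(p,q)$ satisfy $C'(1/6)$ over the free product.
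\end{lem}
\begin{proof}
The syllables $q^{\pm i}$ that occur are pairwise distinct.
So in a reduced product of the $w_j^{\pm1}$, at most two syllables at either end of each word are affected.
For the same reason, pieces have fewer than $20$ syllables, whereas the cyclically reduced relators have more than $180$.
\end{proof}

We use this lemma for two operations.
The first replaces a free subgroup by a free product of two finite groups.

\begin{defn}\label{def:plus}
Let $F$ be free with basis $s_1,\dots,s_k$.
Let $C_1=\gen p$ and $C_2=\gen q$ be finite cyclic groups of order greater than $200(k+1)$.
Embed $F$ in $C=C_1*C_2$ by $s_j\mapsto w_j(p,q)$.
For a group $Y$ containing $F$, put $Y^+=Y*_FC$.
\end{defn}

The group $Y^+$ is the quotient of $Y*C_1*C_2$ by the relators $s_j^{-1}w_j(p,q)$.
So if $Y\in\cS$, then $Y^+\in\cS$ and $Y$ is quasiconvex in $Y^+$.
If $F<Y_1<Y_2$, then normal forms show that $Y_1^+<Y_2^+$ and $Y_1^+\cap Y_2=Y_1$.

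The second operation creates dense free subgroups.
For a group $Y$ and an element $e\in Y$ of infinite order, put
\begin{align*}
Y'&=\bigl\langle Y,a_1,a_2 : ea_ie^{-1}=w_i(a_1,a_2),\ i=1,2\bigr\rangle,\\
Y[e]&=\bigl\langle Y',y : e=w_1(e^{-1}a_1e,\,y)\bigr\rangle .
\end{align*}
If $Y\in\cS$, then $Y[e]\in\cS$ by two applications of Proposition~\ref{prop:S}(2).
For an infinite cyclic group $\gen x$ we write
\[
T=\gen{x}[x],\qquad U=\gen{a_1,a_2,y}<T .
\]
In general $Y[e]=Y*_{e=x}T$.

\begin{lem}\label{lem:T}
\begin{enumerate}[label=(\arabic*)]
\item The group $U$ is free of rank $3$, and $U\cap\gen x=1$.
\item The subgroup $\gen{w_1(a_1,a_2),w_2(a_1,a_2),y}$ is dense in $T$. In particular $U$ is dense.
\item $\chi(T)=0$.
\end{enumerate}
\end{lem}
\begin{proof}
The group $\gen x'$ is an ascending HNN extension of the free group $A=\gen{a_1,a_2}$.
The element $z=x^{-1}a_1x$ is not in $A$, because $a_1\notin\gen{w_1,w_2}=xAx^{-1}$.

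(1) By Greendlinger's lemma \cite[Theorem V.9.3]{LS}, a nontrivial element of $\gen x'*\gen y$ that dies in $T$ contains more than half of a relator.
It therefore has at least two syllables equal to $z^{\pm1}$.
An element $x^mu$ with $u\in A*\gen y$ has at most one such syllable.
So it dies in $T$ only if $m=0$ and $u=1$.

(2) We use the trick of Blass and Neumann \cite{BN}.
In a finite quotient, the images of $xAx^{-1}<A$ have the same order, so they are equal.
Thus the image of $\gen{w_1,w_2}$ contains the images of $A$ and of $z$.
The last relation expresses $x$ in terms of $z$ and $y$.

(3) Over the free group on $x,a_1,a_2,y$, the three relators have length greater than $15000$, the pieces have length less than $1000$, and no relator is a proper power.
So the presentation complex is aspherical, and $\chi(T)=1-4+3$.
\end{proof}

\subsection{A criterion for linearity}

A \emph{coefficient} of $\Gamma$ is a matrix coefficient of a finite-dimensional real representation.
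Coefficients form an algebra that is stable under translations and inversion.
It contains every function that factors through a finite quotient.

\begin{defn}
Let $P,Q<\Gamma$.
A \emph{$(Q,P)$-zero set} is the zero set of a coefficient $f$ satisfying $f(q\gamma p)=f(\gamma)$ for all $q\in Q$, $\gamma\in\Gamma$ and $p\in P$.
The subgroup $P$ is \emph{algebraic} if it is a $(P,P)$-zero set.
\end{defn}

The next proof combines a reflection representation with a leading coefficient argument in the style of Shalen \cite{Sha}.
See \cite{DT} for related results on doubles.

\begin{lem}\label{lem:linear}
Let $\Gamma$ be a countable group that is linear over $\RR$, and let $P<\Gamma$ be algebraic.
\begin{enumerate}[label=(\arabic*)]
\item The group $\Gamma_P$ is linear over $\RR$.
\item If $Q<\Gamma$ is algebraic and $\Sigma$ is a $(Q,P)$-zero set, then $Q_\Sigma=\gen{Q,\ \sigma_{\gamma P}:\gamma\in\Sigma}$ is algebraic in $\Gamma_P$.
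\end{enumerate}
\end{lem}
\begin{proof}
For (1) alone, take $Q=\Sigma=\Gamma$.
Let $f_P,f_Q,f_\Sigma$ be coefficients defining $P,Q,\Sigma$, and let $I=\Gamma/P\sqcup\Gamma/Q$.
Define a symmetric $\Gamma$-invariant function $\kappa$ on $I\times I$ by
\[
\kappa(\gamma P,\gamma'P)=f_P(\gamma^{-1}\gamma')^2+f_P(\gamma'^{-1}\gamma)^2,\qquad
\kappa(\gamma Q,\gamma'P)=f_\Sigma(\gamma^{-1}\gamma'),
\]
and by the analogue of the first formula on $\Gamma/Q\times\Gamma/Q$.
Let $\varepsilon(u,v)$ be $1$ if $u$ and $v$ lie in the same part of $I$, and $0$ otherwise.
Both functions extend to bilinear forms of finite rank on the real vector space with basis $I$.
Let $V$ be the quotient of this space by the intersection of the two radicals. It is finite-dimensional.

Choose $\lambda\in\RR$ transcendental over the countable field generated by the values of $\kappa$, and give $V$ the form $(\,,)=\varepsilon+\lambda\kappa$.
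Then $(v,v)=1$ for all $v\in I$.
The action of $\Gamma$ on $V$ extends to an isometric action of $\Gamma_P$, in which $\sigma_v$ is the reflection $\xi\mapsto\xi-2(\xi,v)v$.
For $u,u'\in I$, the number $(\sigma_{v_1}\cdots\sigma_{v_n}u',u)$ is a polynomial in $\lambda$ of degree at most $n+1$.
Its coefficient of $\lambda^{n+1}$ is
\begin{equation}\label{eq:leading}
(-2)^n\,\kappa(u,v_1)\,\kappa(v_1,v_2)\cdots\kappa(v_n,u').
\end{equation}

(1) We may assume $P\ne\Gamma$.
Given a normal form $\sigma_{v_1}\cdots\sigma_{v_n}$ with $n\ge1$, choose $u\ne v_1$ and $u'\ne v_n$ in $\Gamma/P$.
Then \eqref{eq:leading} is nonzero, while $(u',u)$ has degree at most $1$.
So the kernel of $\Gamma_P\to\Gamma$ acts faithfully on $V$, and $\Gamma_P$ embeds in $\GL(V)\times\Gamma$.

(2) Let $u\in I$ be the coset $Q$, and put $f(g)=(gu,u)-1$ for $g\in\Gamma_P$.
The group $Q_\Sigma$ fixes $u$, so $f$ is bi-invariant under $Q_\Sigma$ and vanishes on it.
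Conversely, suppose that $f(g)=0$, where $g=\sigma_{v_1}\cdots\sigma_{v_n}\gamma$ is in normal form, and put $u'=\gamma Q$.
Repeatedly delete a first letter $\sigma_v$ with $\kappa(u,v)=0$ or a last letter $\sigma_v$ with $\kappa(v,u')=0$.
This does not change $(\sigma_{v_1}\cdots\sigma_{v_n}u',u)$, so by \eqref{eq:leading} every letter is eventually deleted.
Then $0=f(g)=\lambda\kappa(u,u')$, so $\gamma\in Q$ and $u'=u$.
Hence $\kappa(u,v_i)=0$ for all $i$, and $g\in Q_\Sigma$.
\end{proof}

\section{Galois action and a non-separable double coset}\label{sec:galois}

The goal of this section is the following statement, which is all that we use from arithmetic.

\begin{thm}\label{thm:X}
There are a torsion-free hyperbolic group $X$ that is linear over $\RR$, and subgroups $M_1,M_2<X$, such that:
\begin{enumerate}[label=(\arabic*)]
\item $M_1,M_2$ form a malnormal family of infinite quasiconvex subgroups;
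\item $M_1$ and $M_2$ are algebraic;
\item the double coset $M_1M_2$ is not separable.
\end{enumerate}
\end{thm}

\subsection{Complex lines in a ball quotient}

Let $k_0=\QQ(\sqrt2,i)$, and consider the hermitian form $\gen{z,z}=|z_1|^2+|z_2|^2-\sqrt2\,|z_3|^2$ on $\CC^3$.
Its negative lines form the complex hyperbolic plane $\BB$.
Its special unitary group over the integers of $k_0$ is a cocompact lattice in $\SU(2,1)$.
By a theorem of Kazhdan \cite{Kaz} (see also \cite[Chapter VIII]{BW}), this lattice has a torsion-free finite index subgroup $\Lambda$ with $b_1(\Lambda)>0$.
The quotient $\cY=\Lambda\backslash\BB$ is a smooth projective surface.

A point of $\BB$ is \emph{rational} if it is spanned by a vector in $k_0^3$.
A \emph{rational line} is a complex geodesic $\Pi$ through two rational points.
Its stabilizer $\Lambda_\Pi$ acts cocompactly on $\Pi$, since the form is anisotropic over $k_0$.
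So $\cY_\Pi=\Lambda_\Pi\backslash\Pi$ is a smooth projective curve with a morphism to $\cY$.
The subgroup $\Lambda_\Pi$ is separable, because it is the centralizer in $\Lambda$ of the reflection $r_\Pi$ in $\Pi$, and the linear group $\gen{\Lambda,r_\Pi}$ is residually finite.

Let $\cF$ be the union of finitely many $\Lambda$-orbits of rational lines. It is a locally finite family.

\begin{lem}\label{lem:lines}
\begin{enumerate}[label=(\arabic*)]
\item The stabilizers of distinct lines of $\cF$ intersect trivially.
\item There is a constant $\ell$ such that, in any geodesic triangle or quadrilateral whose sides lie on pairwise distinct lines of $\cF$, every side has length at most $\ell$.
\item Let $B<\Lambda$ have finite index, and let $\Pi,\Pi'\in\cF$ be distinct lines that meet. Then the stabilizer $B_\Pi$ is algebraic in $B$. If $B_\Pi B_{\Pi'}$ is separable, then it is a $(B_\Pi,B_{\Pi'})$-zero set.
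\end{enumerate}
\end{lem}
\begin{proof}
(1) A nontrivial element of $\Lambda_\Pi$ is loxodromic with axis in $\Pi$, and a real geodesic lies in only one complex geodesic.

(2) For each $r$ there are finitely many $\Lambda$-orbits of pairs of lines of $\cF$ whose $r$-neighborhoods meet.
The group $\Lambda_\Pi\cap\Lambda_{\Pi'}$ acts cocompactly on the intersection of the closed $r$-neighborhoods of $\Pi$ and $\Pi'$.
By (1), these intersections have uniformly bounded diameter for $\Pi\ne\Pi'$.
The claim follows because triangles and quadrilaterals are uniformly thin.
We also see that distinct lines of $\cF$ are never asymptotic.

(3) Let $\nu$ and $\nu'$ be unit normal vectors of two complex geodesics.
Then $|\gen{\nu',\nu}|<1$ if and only if they meet in a single point, and $|\gen{\nu',\nu}|=1$ if and only if they are equal or asymptotic \cite[Section 3.3]{Gol}.
Take $\nu,\nu'$ normal to $\Pi,\Pi'$.
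The coefficient $|\gen{\gamma\nu,\nu}|^2-1$ shows that $B_\Pi$ is algebraic.

The coefficient $f(\gamma)=|\gen{\gamma\nu',\nu}|^2-|\gen{\nu',\nu}|^2$ vanishes on $B_\Pi B_{\Pi'}$, and it vanishes only when $\gamma\Pi'$ meets $\Pi$.
So its zero set is a finite union of double cosets.
If $B_\Pi B_{\Pi'}$ is separable, choose a finite index normal subgroup $B'<B$ such that $B_\Pi B_{\Pi'}B'$ misses the other double cosets in this union.
Now add to $f^2$ the characteristic function of the complement of $B_\Pi B_{\Pi'}B'$.
\end{proof}

\subsection{Profinite triangles}

\begin{prop}\label{prop:triangle}
There are distinct rational lines $\Pi_0,\Pi_1,\Pi_2$, meeting pairwise, whose stabilizers $\Lambda_0,\Lambda_1,\Lambda_2$ have the following property.
Among the solutions of
\begin{equation}\label{eq:triangle}
d_1d_0d_2=1,\qquad d_i\in\overline{\Lambda_i}\subset\widehat\Lambda,
\end{equation}
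the coordinate $d_1$ takes infinitely many values.
\end{prop}
\begin{proof}
Fix a rational point $o$ and a finite set of nontrivial generators of $\Lambda$.
For each generator $\gamma$, choose a rational point $o_\gamma$ that is not on the line through $o$ and $\gamma o$.
Let $\Pi_1,\Pi_0,\Pi_2$ be the lines containing the segments $[o,\gamma o]$, $[\gamma o,o_\gamma]$, $[o_\gamma,o]$, respectively.
We show that one of these finitely many triangles works.

Choose a finitely generated field $k_1\subset\CC$ over which the following are defined, for all the triangles: the surface $\cY$, the curves $\cY_{\Pi_i}$, their morphisms to $\cY$, and the images in each curve of the two vertices on $\Pi_i$.
For a variety over $k_1$, the group $\Aut(\CC/k_1)$ acts on the \'etale paths of the complex variety that join two $k_1$-points.
This action respects composition of paths and morphisms defined over $k_1$.
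The set of \'etale paths is the profinite completion of the set of homotopy classes of topological paths \cite[Expos\'es V and XII]{SGA}.

For $z,z'\in\BB$, label by $\beta\in\Lambda$ the image in $\cY$ of a path from $z$ to $\beta z'$.
This identifies the \'etale paths between the images of $z$ and $z'$ with $\widehat\Lambda$, and composition becomes multiplication.
If $z,z'\in\Pi$, then the \'etale paths that come from paths between the images of $z,z'$ in $\cY_\Pi$ have labels in $\overline{\Lambda_\Pi}$.

Fix a generator $\gamma$ and let $\alpha\in\Aut(\CC/k_1)$.
Apply $\alpha$ to the images in $\cY$ of the three sides of the triangle, and let $d_1,d_0,d_2$ be the labels of the resulting \'etale paths.
Each side is the image of a path in $\cY_{\Pi_i}$ between $k_1$-points, so $d_i\in\overline{\Lambda_i}$.
The composite of the three sides is the trivial loop, which $\alpha$ fixes.
Hence \eqref{eq:triangle} holds.
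The first side is the loop $\gamma$ based at the image of $o$.
So, for the action on $\widehat\Lambda$ given by this base point, $\alpha(\gamma)=d_1\gamma$.

Suppose that $d_1$ takes only finitely many values for each triangle.
Then every generator has a finite orbit, so $\Aut(\CC/k_1)$ acts on $\widehat\Lambda$ through a finite group.
The same is then true of its action on the maximal torsion-free abelian pro-$2$ quotient of $\widehat\Lambda$.
This quotient is the $2$-adic Tate module of the Albanese variety of $\cY$, which has dimension $b_1(\Lambda)/2>0$.
By the Weil pairing, the determinant of the action is a positive power of the cyclotomic character.
This character has infinite image because $k_1$ is finitely generated, a contradiction.
\end{proof}

From now on $\cF$ is the union of the $\Lambda$-orbits of these three lines, and $\ell$ is given by Lemma~\ref{lem:lines}(2).

\begin{prop}\label{prop:triple}
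After replacing $\Pi_2$ by a $\Lambda$-translate, there is a finite index subgroup $B<\Lambda$ such that, with $D_i$ the stabilizer of $\Pi_i$ in $B$:
\begin{enumerate}[label=(\arabic*)]
\item the lines $\Pi_0,\Pi_1,\Pi_2$ lie in distinct $B$-orbits, and both $\Pi_1$ and $\Pi_2$ meet $\Pi_0$;
\item every nontrivial element of $B$ moves every point of $\BB$ by more than $\ell$;
\item some $h\in B\setminus D_1D_0D_2$ lies in $\overline{D_1}\,\overline{D_0}\,\overline{D_2}$.
\end{enumerate}
\end{prop}
\begin{proof}
The set $\Theta=\Lambda_1\cap\Lambda_2\Lambda_0$ is finite.
Indeed, if $d\in\Theta$, then $d\Pi_0$ meets both $\Pi_1$ and $\Pi_2$ and differs from them.
By Lemma~\ref{lem:lines}(2), the point $d(\Pi_0\cap\Pi_1)$ is then within $\ell$ of $\Pi_1\cap\Pi_2$.

Choose a solution of \eqref{eq:triangle} with $d_1\notin\Theta$.
Since $\Lambda$ is residually finite and cocompact, and the $\Lambda_i$ are separable, there is a finite index normal subgroup $B$ such that (2) holds, the three lines lie in distinct $B$-orbits, and $d_1\notin\Theta\overline B$.
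Choose $\delta_i\in\Lambda_i$ congruent to $d_i$ modulo $\overline B=\widehat B$.
Write
\[
d_1=\delta_1d_1',\qquad d_0=d_0'\delta_0,\qquad d_2=d_2'\delta_2,\qquad\text{with } d_i'\in\overline{B\cap\Lambda_i}.
\]
Then \eqref{eq:triangle} becomes
\[
d_1'\,d_0'\,(\delta_0d_2'\delta_0^{-1})=h,\qquad\text{where } h=\delta_1^{-1}\delta_2^{-1}\delta_0^{-1}\in\Lambda\cap\overline B=B.
\]
If this equation had a solution $d_i''\in B\cap\Lambda_i$, then $\delta_1d_1''$ would be an element of $\Theta$ congruent to $d_1$.
So (3) holds once $\Pi_2$ is replaced by $\delta_0\Pi_2$.

The new line meets $\Pi_0=\delta_0\Pi_0$.
Since $B$ is normal, $\Lambda$ permutes the $B$-orbits of lines.
Hence $\delta_0\Pi_2$ is not in the orbit of $\delta_0\Pi_0$, and $h\delta_0\Pi_2=\delta_1^{-1}\Pi_2$ is not in the orbit of $\delta_1^{-1}\Pi_1=\Pi_1$.
\end{proof}

\subsection{From three subgroups to two}

\begin{proof}[Proof of Theorem~\ref{thm:X}]
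If $D_iD_0$ is not separable in $B$ for some $i\in\{1,2\}$, take $X=B$ with the subgroups $D_i$ and $D_0$.
Lemma~\ref{lem:lines} and Proposition~\ref{prop:triple}(1) give the other requirements.
So we assume that $D_1D_0$ and $D_2D_0$ are separable.

Let $X$ be the index two subgroup $B*_{D_0}B^\sigma$ of $B*_{D_0}(D_0\times\gen\sigma)$, where $B^\sigma=\sigma B\sigma$.
It is torsion-free, hyperbolic by Proposition~\ref{prop:comb}, and linear over $\RR$ by Lemma~\ref{lem:linear}(1).
For $i=1,2$ put
\[
M_i=X\cap\gen{D_i,\sigma}=\gen{D_i,D_i^\sigma}.
\]
This subgroup is algebraic, by Lemma~\ref{lem:lines}(3) and Lemma~\ref{lem:linear}(2) with $Q=D_i$ and $\Sigma=D_iD_0$.

Let $\cT$ be the Bass--Serre tree of $X$, with a base edge joining the vertices $b$ and $b^\sigma$ fixed by $B$ and $B^\sigma$.
The edges at $b$ correspond to the $B$-translates of $\Pi_0$.
Since $D_i\cap D_0=1$, we have $M_i=D_i*D_i^\sigma$, and the $M_i$-orbit of the base edge is the Bass--Serre tree $\cT_i$ of this free product.
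The edges of $\cT_i$ at $b$ correspond to the lines $p\Pi_0$ with $p\in D_i$, all of which meet $\Pi_i$.
Let $z_i$ be the point $\Pi_0\cap\Pi_i$.

\smallskip\noindent\emph{Quasiconvexity.}
In the ball model centered at $z_i$, the lines $\Pi_0$ and $\Pi_i$ are distinct linear discs, and nearest point projection to $\Pi_i$ is the linear orthogonal projection.
So $\Pi_0$ has bounded projection, and $\dist(\Pi_0,p\Pi_0)\ge\dist(z_i,pz_i)-\mathrm{const}$ for $p\in D_i$.
Hence there is $c>0$ such that, in word metrics, $\dist_B(D_0,pD_0)\ge c\,|p|_{D_i}$ for all nontrivial $p\in D_i$.

Generate $X$ by generators of $B$ and their $\sigma$-conjugates.
Let $\mu\in M_i$ have syllables $p_1,\dots,p_n$, regarded as elements of $D_i$, and let $\mu_0=1,\mu_1,\dots,\mu_n=\mu$ be its prefixes.
The edges $\mu_jD_0$ form a geodesic in $\cT$.
So any path from $1$ to $\mu$ in the Cayley graph visits these cosets in order.
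The folding map $X\to B$ is $1$-Lipschitz, so the path has length at least $\sum_j\dist_B(D_0,p_jD_0)\ge c\sum_j|p_j|_{D_i}$.
Thus $M_i$ is undistorted, and hence quasiconvex.

\smallskip\noindent\emph{Malnormality.}
Let $1\ne\mu\in M_i\cap xM_jx^{-1}$. Then $\mu$ preserves both $\cT_i$ and $x\cT_j$.
If $\mu$ is elliptic, it is conjugate into $D_i$ or $D_i^\sigma$, so it fixes exactly one vertex by Lemma~\ref{lem:lines}(1).
In either case the fixed vertex or the axis of $\mu$ lies in $\cT_i\cap x\cT_j$.
After conjugating by an element of $\gen{M_i,\sigma}$, we may assume that it contains $b$.
Then $x\in\beta M_j$ for some $\beta\in B$.

We claim that $\beta\Pi_j=\Pi_i$.
If $\mu$ is elliptic, then $\mu\in D_i\cap\beta D_j\beta^{-1}$, and Lemma~\ref{lem:lines}(1) applies.
Otherwise, the two edges of the axis at $b$ give distinct lines $p\Pi_0$ and $p'\Pi_0$, with $p,p'\in D_i$, that meet both $\Pi_i$ and $\beta\Pi_j$.
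If $\beta\Pi_j\ne\Pi_i$, these four distinct lines carry a quadrilateral with side $[pz_i,p'z_i]$.
This side is longer than $\ell$, contradicting Lemma~\ref{lem:lines}(2).
The claim gives $i=j$ and $\beta\in D_i$, so $x\in M_i$.

\smallskip\noindent\emph{The double coset.}
Write $h=d_1d_0d_2$ with $d_i\in\overline{D_i}$.
Since $\sigma$ centralizes $D_0$, in $\widehat X$ we have
\[
h^\sigma=d_1^\sigma d_0d_2^\sigma=(d_1^\sigma d_1^{-1})\,h\,(d_2^{-1}d_2^\sigma)\in\overline{M_1}\,h\,\overline{M_2}.
\]
On the other hand, $h\notin D_1D_0D_2$ means that $\cT_1$ and $h\cT_2$ share no edge at $b$.
So $\cT_1\cap h\cT_2=\{b\}$, and by symmetry $\cT_1\cap h^\sigma\cT_2=\{b^\sigma\}$.
If $h^\sigma=\mu_1h\mu_2$ with $\mu_i\in M_i$, then $\mu_1b=b^\sigma$.
This is impossible, since $b$ and $b^\sigma$ lie in different $X$-orbits.
Thus $M_1hM_2$ is not separable, and the subgroups $M_1$ and $hM_2h^{-1}$ have all the required properties.
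\end{proof}

\begin{rmk}\label{rmk:nonrf}
If all hyperbolic groups were residually finite, then products of quasiconvex subgroups of hyperbolic groups would be separable, by \cite{AGM} and \cite{Min}.
So Theorem~\ref{thm:X} implies that some hyperbolic group is not residually finite.
This is known from \cite{OAI,LM}, by quite different methods.
\end{rmk}

\section{Amalgams along profinitely conjugate subgroups}\label{sec:machine}

In this section we prove the result from which both main theorems are derived.

\begin{thm}\label{thm:machine}
Let $C=C_1*C_2$ be a free product of two nontrivial finite groups.
There are a hyperbolic group $N$ and embeddings $\iota,\iota':C\to N$ with the following properties.
For finitely generated groups $L$ and $J$ containing $C$, put
\[
\cG(L,J)=L*_{C=\iota(C)}N*_{\iota'(C)=C}J .
\]
\begin{enumerate}[label=(\arabic*)]
\item There is $g\in\widehat N$ such that $\iota'(c)=g\,\iota(c)\,g^{-1}$ in $\widehat N$ for all $c\in C$.
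\item If $L$ and $J$ are hyperbolic, then $\cG(L,J)$ is hyperbolic.
\item Suppose that $L$ and $J$ have embeddings into a countable group $\Omega$ that agree on $C$. If $\Omega$ is linear over $\RR$, then so is $\cG(L,J)$. If $\Omega$ is residually finite, then so is $\cG(L,J)$.
\end{enumerate}
\end{thm}

\subsection{The construction and its finite quotients}

Take $X,M_1,M_2$ from Theorem~\ref{thm:X}.
Choose $t\in X\setminus M_1M_2$ with $t=m_1m_2$ in $\widehat X$, where $m_i\in\overline{M_i}$.
Define
\[
N=(C_1\times M_1)*_{M_1}X*_{M_2}(M_2\times C_2).
\]
Put $V_i=X/M_i$.
For $v=xM_i\in V_i$, the subgroup $C_v=xC_ix^{-1}$ and its identification with $C_i$ depend only on $v$.
The kernel $N_0$ of the retraction $N\to X$ is the free product of all the $C_v$.
For a pair $\bv=(v_1,v_2)\in V_1\times V_2$, let $C_\bv=C_{v_1}*C_{v_2}$, which is a copy of $C$.
Let $\iota$ and $\iota'$ be the embeddings given by the pairs
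\[
\bv_0=(M_1,M_2),\qquad \bv_1=(M_1,tM_2).
\]
By malnormality $X$ acts freely on $V_1\times V_2$.
The pairs $\bv_0$ and $\bv_1$ lie in different orbits because $t\notin M_1M_2$.

\begin{proof}[Proof of Theorem~\ref{thm:machine}(1)]
In $\widehat N$, the element $m_i$ centralizes $C_i$.
So $g=m_1$ centralizes $C_1$, and $gcg^{-1}=tct^{-1}$ for $c\in C_2$.
\end{proof}

\begin{cor}\label{cor:pair}
Let $C<J_1<J_2$.
Suppose that every homomorphism from $L*_CJ_1$ to a finite group extends uniquely to $L*_CJ_2$.
Then the inclusion $\cG(L,J_1)<\cG(L,J_2)$ induces an isomorphism of profinite completions.
\end{cor}
\begin{proof}
A homomorphism from $\cG(L,J)$ to a finite group $\Phi$ is a triple of homomorphisms $\phi_L,\phi_N,\phi_J$ with $\phi_L|_C=\phi_N\iota$ and $\phi_J|_C=\phi_N\iota'$.
By (1), conjugating $\phi_J$ by $\widehat{\phi_N}(g)^{-1}$ turns the last condition into $\phi_J|_C=\phi_N\iota$.
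This identifies $\Hom(\cG(L,J),\Phi)$ with $\Hom\bigl(N*_{\iota(C)=C}(L*_CJ),\Phi\bigr)$, naturally in $J$.
\end{proof}

\subsection{Being hyperbolic}

\begin{proof}[Proof of Theorem~\ref{thm:machine}(2)]
The group $N$ is hyperbolic by Proposition~\ref{prop:comb}.
By the same proposition, it suffices to show that $C_{\bv_0},C_{\bv_1}$ is an almost malnormal family of quasiconvex subgroups of $N$.

The group $C_\bv$ lies in $N_0$, so it acts on the Bass--Serre tree of $N$ with finite vertex stabilizers.
Being finitely generated, it acts properly and cocompactly on a subtree.
Its orbit map is therefore a quasi-isometric embedding, so $C_\bv$ is undistorted in $N$, and hence quasiconvex.

Suppose that $C_{\bv_i}\cap nC_{\bv_j}n^{-1}$ is infinite, and write $n=n_0x$ with $n_0\in N_0$ and $x\in X$.
Then $C_{\bv_i}\cap n_0C_{x\bv_j}n_0^{-1}$ contains an element of infinite order.
Its cyclically reduced form in the free product $N_0$ involves exactly the two factors of $C_{\bv_i}$, and also exactly the two factors of $C_{x\bv_j}$.
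Hence $x\bv_j=\bv_i$, which forces $i=j$ and $x=1$.
Finally $n_0\in C_{\bv_i}$, because free factors are malnormal.
\end{proof}

\subsection{Being linear and residually finite}

We embed $\cG(L,J)$ in an extension of a right-angled Coxeter group, following the method of Haglund and Wise \cite{HW}.
For a group $\Omega$ with finite subgroups $C_1,C_2$, let $W_0$ be the right-angled Coxeter group with generators
\[
\sigma(\omega C_1,v_2),\quad \tau(\omega C_2,v_1)\qquad(\omega\in\Omega,\ v_i\in V_i).
\]
The generators $\sigma(\omega C_1,v_2)$ and $\tau(\omega'C_2,v_1)$ commute when $\omega C_1\cap\omega'C_2\ne\emptyset$, and there are no other commutation relations.
The group $\Gamma=\Omega\times X$ permutes the generators, and we set $W(\Omega)=W_0\rtimes\Gamma$.

\begin{lem}\label{lem:W}
Let $\Omega$ be countable.
If $\Omega$ is linear over $\RR$, then so is $W(\Omega)$.
If $\Omega$ is residually finite, then so is every finitely generated subgroup of $W(\Omega)$.
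\end{lem}
\begin{proof}
Suppose that $\Omega<\GL(d,\RR)$.
The coefficient $\prod_{a\in C_i,\,b\in C_j}\|a\omega b-1\|^2$, with the Euclidean norm on matrices, shows that $C_iC_j$ is a $(C_i,C_j)$-zero set.
By taking sums of squares, we see that $P=C_1\times M_2$ and $Q=C_2\times M_1$ are algebraic in $\Gamma$.
Also $\Sigma=C_2C_1\times X$ is a $(Q,P)$-zero set.
Comparing presentations gives $W(\Omega)=(\Gamma_P)_{Q_\Sigma}$, which is linear over $\RR$ by Lemma~\ref{lem:linear}.

Now let $\Omega$ be residually finite.
A finite quotient $\Phi$ of $\Omega$, equipped with the images of $C_1$ and $C_2$, gives a homomorphism $W(\Omega)\to W(\Phi)$ to a linear group.
An element outside $W_0$ clearly survives for some $\Phi$.
A nontrivial element of $W_0$ involves finitely many generators.
Since the sets $C_iC_j$ are finite, we can choose $\Phi$ so that these generators stay distinct and acquire no new commutation relations.
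Then the element survives in $W(\Phi)$.
We conclude by Malcev's theorem that finitely generated linear groups are residually finite.
\end{proof}

Theorem~\ref{thm:machine}(3) follows from this lemma and the next.

\begin{lem}\label{lem:embed}
If $C<L<\Omega$ and $C<J<\Omega$, then $\cG(L,J)$ embeds in $W(\Omega)$.
\end{lem}
\begin{proof}
For $\bv\in V_1\times V_2$, let $K_\bv$ be a copy of $L$ if $\bv\in X\bv_0$, a copy of $J$ if $\bv\in X\bv_1$, and a copy of $C$ otherwise.
Let $K$ be the quotient of the free product of the $K_\bv$ in which the copies of $C_i$ are identified whenever the pairs have the same $i$-th coordinate $v$.
We call this common subgroup $C_v$.
Since $X$ acts freely on $V_1\times V_2$, comparing presentations gives $\cG(L,J)=K\rtimes X$.
In particular, the groups $K_\bv$ embed in $K$.

Abbreviate $\sigma_{v_2}=\sigma(C_1,v_2)$ and $\tau_{v_1}=\tau(C_2,v_1)$. These two involutions commute.
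For $\bv=(v_1,v_2)$, regard $K_\bv$ as a subgroup of $\Omega$, and map it to $W(\Omega)$ by
\[
\omega\longmapsto(\sigma_{v_2}\tau_{v_1})\,\omega\,(\sigma_{v_2}\tau_{v_1}).
\]
An element $c\in C_1$ commutes with $\sigma_{v_2}$, so its image $\tau_{v_1}c\,\tau_{v_1}$ depends only on $v_1$.
Likewise the image of $c\in C_2$ depends only on $v_2$.
So we obtain an $X$-equivariant homomorphism $K\to W_0\rtimes\Omega$, and hence a homomorphism $\cG(L,J)\to W(\Omega)$.
It suffices to prove that it is injective on $K$.

Let $\Delta$ be the square complex with vertex set $\{o\}\sqcup V_1\sqcup V_2\sqcup(V_1\times V_2)$ and with one square $(o,v_1,\bv,v_2)$ for each pair $\bv=(v_1,v_2)$.
Attach the group $K_\bv$ to the vertex $\bv$, the group $C_v$ to the vertex $v$ and to the edges $[v,\bv]$, and the trivial group to all other cells.
Let $\widetilde\Delta$ be the development, that is, the quotient of $K\times\Delta$ in which $(k,z)\sim(k',z)$ if $k^{-1}k'$ lies in the group of the open cell containing $z$.
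This square complex is connected, because the $K_\bv$ generate $K$.
The stabilizer of $o$ in $K$ is trivial.

Let $\mathcal D$ be the Davis complex of $W_0$.
It is a CAT(0) square complex with vertex set $W_0$, and the link of each vertex is the commutation graph of the generators.
The group $W(\Omega)$ acts on $\mathcal D$, with $\Gamma$ fixing the vertex $1$.
Map $\Delta$ to $\mathcal D$ by
\[
o\mapsto1,\qquad v_1\mapsto\tau_{v_1},\qquad v_2\mapsto\sigma_{v_2},\qquad \bv\mapsto\sigma_{v_2}\tau_{v_1}.
\]
The group of each cell fixes the image of that cell, so this extends to a $K$-equivariant map $\widetilde\Delta\to\mathcal D$.
We describe it on links.
\begin{itemize}
\item The link of $o$ is the complete bipartite graph on $V_1\sqcup V_2$. Its vertices go to the generators $\tau(C_2,v_1)$ and $\sigma(C_1,v_2)$.
\item The link of $v_1$ is the complete bipartite graph on the edges $c[v_1,o]$ with $c\in C_1$ and the edges $[v_1,(v_1,v_2)]$ with $v_2\in V_2$. These go to $\tau(cC_2,v_1)$ and $\sigma(C_1,v_2)$, which are distinct because $C_1\cap C_2=1$. The link of $v_2$ is symmetric.
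\item The link of $\bv$ has vertex set $K_\bv/C_1\sqcup K_\bv/C_2$, and two cosets are joined by a single edge when they intersect. The cosets $\omega C_1$ and $\omega C_2$ go to $\sigma(\omega C_1,v_2)$ and $\tau(\omega C_2,v_1)$.
\end{itemize}
In each case the link embeds as a full subgraph. So the map is a local isometry.
A local isometry from a connected square complex to a CAT(0) square complex is injective (see \cite[Section 2]{HW} and \cite[Proposition II.4.14]{BH}).
An element of $K$ with trivial image in $W(\Omega)$ therefore fixes $o$, and so it is trivial.
\end{proof}

\section{Linearity of hyperbolic groups}\label{sec:main1}

We now prove the first main result.

\begin{thm}\label{thm:main1}
There are torsion-free residually finite hyperbolic groups $G_1<G_2$ such that:
\begin{enumerate}[label=(\arabic*)]
\item the inclusion induces an isomorphism $\widehat{G_1}\cong\widehat{G_2}$;
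\item $G_1$ embeds in $\GL(d,\RR)$ for some $d$;
\item $G_2$ is not linear over any field.
\end{enumerate}
\end{thm}

\subsection{The construction of the Grothendieck pair}

We begin with an element that is visible in finite quotients but has finite order in every linear representation.
Obstructions of this kind were used by Dru\c tu and Sapir \cite{DS}.
Let $E$ be the group with generators $a,b_1,b_2,c_2,c_3$ and relations
\[
[b_1,b_2]=a,\qquad [a,b_1]=[a,b_2]=[c_2,c_3]=1,\qquad ac_2a^{-1}=c_2^2,\qquad ac_3a^{-1}=c_3^3 .
\]
Put $f=c_2c_3$.

\begin{lem}\label{lem:E}
\begin{enumerate}[label=(\arabic*)]
\item For every $n\ge1$, there is a finite quotient $E_n$ of $E$ in which $f$ has order $n$.
\item The image of $f$ has finite order in every finite-dimensional representation of $E$ over a field.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Write $n=n'n''$ with $n'$ odd and $n''$ a power of $2$.
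Let $m$ be the order of the automorphism $(u,v)\mapsto(2u,3v)$ of $A=\ZZ/n'\times\ZZ/n''$.
Let the center $\gen a$ of the Heisenberg group $\mathrm{Heis}(\ZZ/m)=\gen{b_1,b_2}$ act on $A$ through this automorphism, and let $A'\supset A$ be the induced module.
Then $c_2\mapsto(1,0)$ and $c_3\mapsto(0,1)$ define a homomorphism $E\to A'\rtimes\mathrm{Heis}(\ZZ/m)$ under which $f$ has order $n$.

(2) We may assume that the field is algebraically closed.
The matrix of $c_j$ is conjugate to its $j$-th power, so it has a positive power $u$ that is unipotent.
In positive characteristic, $u$ has finite order.
In characteristic zero, $a(\log u)a^{-1}=j\log u$.
Each generalized eigenspace of $a$ is preserved by $b_1$ and $b_2$, so $a$ has determinant $1$ on it.
Thus the eigenvalues of $a$, and of conjugation by $a$, are roots of unity, which forces $\log u=0$.
So the commuting matrices of $c_2$ and $c_3$ both have finite order.
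\end{proof}

The Rips construction \cite{Rips} gives an exact sequence
\[
1\to R_0\to R\to E\to1
\]
in which $R$ is a finitely presented $C'(1/6)$ group and $R_0=\gen{r_1,r_2}$.
Choose a preimage $e\in R$ of $f$. It has infinite order.

Let $T_0$ be a copy of $T$, and put $Y=T_0*R\in\cS$.
Using the generators $a_1,a_2,y$ of $T_0$, and writing $w_j=w_j(a_1,a_2)$, define
\[
S=\gen{w_1,\ w_2,\ y,\ w_3r_1,\ w_4r_2}<Y .
\]
By Lemmas~\ref{lem:words} and~\ref{lem:T}(1), the elements $w_1,w_2,y,w_3,w_4$ freely generate a free subgroup of $T_0$.
So $S$ is free, and the retraction $Y\to T_0$ is injective on $S$.
From now on, $T$ and $U$ denote the new copies in
\[
Y[e]=T_0*(R*_{e=x}T).
\]

\begin{lem}\label{lem:Sclosure}
\begin{enumerate}[label=(\arabic*)]
\item The closure of $S$ in $Y$ contains $R_0$.
\item The subgroups $S$ and $T$ of $Y[e]$ generate their free product, and the closure of $S$ in $Y[e]$ meets $S*T$ exactly in $S$.
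\end{enumerate}
\end{lem}
\begin{proof}
(1) The closure contains $T_0$ by Lemma~\ref{lem:T}(2), so it contains $r_1$ and $r_2$.

(2) Let $w$ be an element of the abstract free product $S*T$ that is not in $S$.
Choose a finite quotient $\Phi$ of $T\cong T_0$ in which the $T$-syllables of $w$ survive, and in which the images in $T_0$ of its $S$-syllables survive.
Let $n$ be the order of $x$ in $\Phi$.
Using $R\to E\to E_n$, we get a homomorphism to a virtually free group,
\[
Y[e]\longrightarrow\Phi*(E_n*_{f=x}\Phi).
\]
It sends $S$ into the first free factor, and it sends $w$ to a reduced word outside that factor.
Finite subgroups of residually finite groups are separable.
So the image of $w$ in $Y[e]$ is not in the closure of $S$, and both claims follow.
\end{proof}

Apply Definition~\ref{def:plus} to the free group $F=S*U<Y[e]$, and apply Theorem~\ref{thm:machine} to the resulting group $C$.
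Let $\theta$ be a new involution, and define
\[
L=Y[e]^+,\qquad J_1=\bigl((S\times\gen\theta)*U\bigr)^+,\qquad J_2=\bigl((S\times\gen\theta)*T\bigr)^+ .
\]
Then $J_1<J_2$. We put $\cG_i=\cG(L,J_i)$.

\begin{prop}\label{prop:iso}
The inclusion $\cG_1<\cG_2$ induces an isomorphism of profinite completions.
\end{prop}
\begin{proof}
The group $L*_CJ_2$ is obtained from $L*_CJ_1$ by amalgamating a copy of $T$ along $U$.
Let $\phi$ be a homomorphism from $L*_CJ_1$ to a finite group.
Then $\phi|_U$ extends to $T$, because $U<T<L$.
The extension is unique because $U$ is dense in $T$.
So Corollary~\ref{cor:pair} applies.
\end{proof}

\subsection{Being hyperbolic and residually finite}

The groups $L,J_1,J_2$ belong to $\cS$.
So $\cG_1$ and $\cG_2$ are hyperbolic by Theorem~\ref{thm:machine}(2).

\begin{prop}\label{prop:G2rf}
The group $\cG_2$ is residually finite.
\end{prop}
\begin{proof}
Let $Z$ be the closure of $S$ in $L$, and let $\Omega=L*_Z(Z\times\gen\theta)$.
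This group is residually finite by Lemma~\ref{lem:rf}.

Every finite index subgroup of $Y[e]$ is quasiconvex in $L$, hence separable in $L$.
So $Z$ lies in the closure of $S$ in $Y[e]$.
Consider the subgroup $L_0=(S*T)^+$ of $L$.
Since $L_0\cap Y[e]=S*T$, Lemma~\ref{lem:Sclosure}(2) gives $Z\cap L_0=S$.
By normal forms, the subgroup of $\Omega$ generated by $L_0$ and $\theta$ is
\[
L_0*_S(S\times\gen\theta)\cong J_2 .
\]
Thus $L$ and $J_2$ have embeddings into $\Omega$ that agree on $C$, and Theorem~\ref{thm:machine}(3) applies.
\end{proof}

\subsection{Representations of the two groups}

\begin{prop}\label{prop:G1linear}
The group $\cG_1$ is linear over $\RR$.
\end{prop}
\begin{proof}
The group $(Y\times\gen\theta)[e]=(Y\times\gen\theta)*_{e=x}T$ belongs to $\cS$ and contains $Y[e]$.
Both $S\times\gen\theta$ and $U$ meet the amalgamated cyclic group trivially, so they generate their free product.
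Hence $\Omega=(Y\times\gen\theta)[e]^+$ contains $L$ and $J_1$, with the same copy of $C$.
Since $\Omega\in\cS$ is linear over $\ZZ$, Theorem~\ref{thm:machine}(3) applies.
\end{proof}

\begin{prop}\label{prop:G2nonlinear}
The group $\cG_2$ is not linear over any field.
\end{prop}
\begin{proof}
The group $\cG_2$ contains one copy of $S*T$ in $L$ and another in $J_2$. We mark the second with primes.
Let $g\in\widehat{\cG_2}$ be the image of the element in Theorem~\ref{thm:machine}(1), so that $s'=gsg^{-1}$ for all $s\in S*U$.
Since $U$ is dense in $T$, the same formula holds on $T$. In particular $x'=geg^{-1}$.
The element $\theta$ commutes with $S'$, so $\theta_0=g^{-1}\theta g$ commutes with $S$.
By Lemma~\ref{lem:Sclosure}(1), $\theta_0$ commutes with $R_0$.

Let $\rho:\cG_2\to\GL(d,k)$ be a representation over a field.
The matrix entries generate a finitely generated integral domain $A$.
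Complete $A$ at a maximal ideal and divide by a minimal prime.
The result is a profinite integral domain $A'$, and $A$ embeds in $A'$ because completion is flat.
So $\rho$ extends to $\widehat{\cG_2}\to\GL(d,A')<\GL(d,k')$, where $k'$ is the fraction field of $A'$.

Consider the space of $d\times d$ matrices over $k'$ that commute with $\rho(R_0)$. It contains $\rho(\theta_0)$.
The group $R$ acts linearly on this space by conjugation, and the action factors through $E=R/R_0$.
By Lemma~\ref{lem:E}(2), there is $n\ge1$ such that $\rho(e)^n$ commutes with $\rho(\theta_0)$.
Conjugating by $\rho(g)$, we get
\[
\rho\bigl([\theta,(x')^n]\bigr)=1 .
\]
This commutator is nontrivial in the free product $(S'\times\gen\theta)*T'<\cG_2$.
So $\rho$ is not faithful.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main1}]
The hyperbolic group $\cG_2$ has finitely many conjugacy classes of torsion elements, and it is residually finite.
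So it has a torsion-free subgroup $G_2$ of finite index. Put $G_1=\cG_1\cap G_2$.
Statements (1) and (2) follow from Propositions~\ref{prop:iso} and~\ref{prop:G1linear}.
A faithful representation of $G_2$ would induce a faithful representation of $\cG_2$, so (3) follows from Proposition~\ref{prop:G2nonlinear}.
\end{proof}

\section{Infinitely many hyperbolic groups with the same completion}\label{sec:main2}

It remains to prove the second main result. The letters $F$, $Y$ and $L$ take new meanings here.

\begin{thm}\label{thm:main2}
There are torsion-free hyperbolic groups $H_0<H_1<H_2<\cdots$ such that:
\begin{enumerate}[label=(\arabic*)]
\item every inclusion $H_n<H_{n+1}$ induces an isomorphism of profinite completions;
\item the union of the $H_n$ embeds in $\GL(d,\RR)$ for some $d$;
\item the Euler characteristics $\chi(H_n)$ are strictly increasing, so the $H_n$ are pairwise non-isomorphic.
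\end{enumerate}
\end{thm}

\subsection{The construction of the chain}

Put $Y_0=T*\gen{y_1}*\gen{y_2}$, where $y_1$ and $y_2$ have infinite order.
The subgroup $F=U*\gen{y_1}*\gen{y_2}$ is dense in $Y_0$, and it is free with basis $(s_1,\dots,s_5)=(a_1,a_2,y,y_1,y_2)$.
Form the HNN extension
\[
Y=\bigl\langle Y_0,r : rs_jr^{-1}=w_j(y_1,y_2),\ 1\le j\le5\bigr\rangle .
\]
It belongs to $\cS$ by Lemma~\ref{lem:words} and Proposition~\ref{prop:S}(2).
Let $Y_n<Y$ be generated by the subgroups $r^iY_0r^{-i}$ with $0\le i\le n$.

\begin{lem}\label{lem:Yn}
The group $Y_n$ belongs to $\cS$, the subgroup $F$ is dense in $Y_n$, and $\chi(Y_n)=2n-2$.
\end{lem}
\begin{proof}
For $n=0$ this follows from Lemma~\ref{lem:T}.
The groups $r^iY_0r^{-i}$ are the stabilizers of consecutive vertices on the axis of $r$ in the Bass--Serre tree, so
\[
Y_n=Y_0*_{rFr^{-1}}\bigl(rY_{n-1}r^{-1}\bigr).
\]
This is a quotient of $T*\gen{y_1}*\gen{y_2}*rY_{n-1}r^{-1}$ by relators as in Lemma~\ref{lem:words}, so $Y_n\in\cS$ by induction.
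The closure of $F$ in $Y_n$ contains $Y_0$.
It therefore contains $rFr^{-1}$, which is dense in $rY_{n-1}r^{-1}$ by induction.
Finally, $\chi(Y_n)-\chi(Y_{n-1})=\chi(Y_0)-\chi(F)=-2+4$.
\end{proof}

\subsection{Profinite completions and Euler characteristics}

\begin{proof}[Proof of Theorem~\ref{thm:main2}]
Apply Definition~\ref{def:plus} to $F$, and put $L=Y^+$ and $\mathcal H_n=\cG(L,Y_n^+)$.
Then
\[
\mathcal H_0<\mathcal H_1<\cdots<\cG(L,L).
\]
By Theorem~\ref{thm:machine}, with $\Omega=L$, all these groups are hyperbolic and linear over $\RR$.

Since $F<Y_n<L$ and $F$ is dense in $Y_n$, every homomorphism from $L$ to a finite group extends uniquely to $L*_CY_n^+=L*_FY_n$.
So Corollary~\ref{cor:pair} shows that $\mathcal H_n<\mathcal H_{n+1}$ induces an isomorphism of completions.

We have $\mathcal H_n=(L*_CN)*_FY_n$, and all the groups involved are virtually torsion-free and hyperbolic.
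The formula for the rational Euler characteristic of an amalgam \cite[Section IX.7]{Bro} and Lemma~\ref{lem:Yn} give $\chi(\mathcal H_n)=\chi(\mathcal H_0)+2n$.

By Selberg's lemma, $\cG(L,L)$ has a finite quotient with torsion-free kernel.
Let $H_n$ be the intersection of this kernel with $\mathcal H_n$.
Since $\mathcal H_0$ is dense in $\mathcal H_n$, the index $m=[\mathcal H_n:H_n]$ does not depend on $n$.
The groups $H_n$ satisfy (1) and (2), and $\chi(H_n)=m\bigl(\chi(\mathcal H_0)+2n\bigr)$.
\end{proof}

\end{document}
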